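\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=2cm,bottom=2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
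\renewcommand{\emptyset}{\varnothing}

\title{Non-uniqueness for continuum percolation on symmetric spaces using asymptotic transitivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that Poisson--Voronoi percolation on any symmetric space of non-compact type has a phase with infinitely many unbounded clusters, at every intensity. The same holds for the Boolean model with any fixed radius.

Following Higgs, we obtain the Poisson process by thinning one of much higher intensity, whose points all play nearly the same role. This lets us show that subcritical clusters have finite mean volume. The geometry of the space then makes the critical two-point function decay at twice the rate needed by a finite-size criterion for non-uniqueness.

The result covers hyperbolic space in dimensions three and higher, where earlier results were confined to extreme values of the parameters.
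\end{abstract}

\section{Introduction}

Scatter points at random in a space $X$, give each point the region which is nearer to it than to any other, and colour each region black with probability $p$. When the points form a Poisson process of intensity $\lambda$, this is \emph{Poisson--Voronoi percolation}. If each point is instead given a ball of radius $R$, the black set is the \emph{Boolean model}, whose clusters are those of the random geometric graph.

Unbounded black clusters appear at a threshold $p_c$, and a unique one first appears at a threshold $p_u \geq p_c$. In Euclidean space these coincide. Benjamini and Schramm \cite{BS96} conjectured that $p_c < p_u$ for Bernoulli percolation on every nonamenable quasi-transitive graph. The corresponding question in the continuum is whether $p_c<p_u$ in hyperbolic space $\bbH^n$, and in the other symmetric spaces of non-compact type.

In $\bbH^2$ the answer is yes, by planar arguments of Benjamini and Schramm \cite{BS01} for the Voronoi model and of Tykesson \cite{tykesson} for the Boolean model. For $n \geq 3$, Tykesson proved non-uniqueness for the Boolean model when $R$ is large, and Dickson \cite{dickson} proved it for sufficiently spread-out random connection models. For the Voronoi model, Irlbeck and M\"uller \cite{IM} recently showed that $\inf_\lambda p_u > 0$, which separates the thresholds wherever $p_c$ is small enough. As $\lambda \to \infty$ both thresholds converge to the Euclidean one \cite{BDRS}, and in many spaces of higher rank both tend to zero as $\lambda \to 0$ \cite{GR}. So any gap between them can be arbitrarily narrow.

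Theorems for graphs, such as those of Hutchcroft \cite{hyperbolic,nonunimodular}, concern independent percolation on a fixed quasi-transitive graph. The adjacency graph of the cells is random and has unbounded degrees, and once we average over it the colours of nearby locations are dependent.

We will prove that $p_c<p_u$ for both models, in \emph{every} symmetric space of non-compact type and for \emph{all} values of $\lambda$ and $R$. To our knowledge this was open already in $\bbH^3$.

Our starting point is an idea of Higgs \cite{higgs}. He builds the Euclidean random connection model by site percolation on a much denser one, and shows that the denser graph is asymptotically vertex-transitive: no vertex is unusually likely to be connected to a ghost field. A sharpness proof written for transitive graphs can then be run on it. Similar two-stage constructions appear in \cite{ABGM,AB}. We apply this idea with Hutchcroft's ghost-field form \cite{exponents} of the OSSS inequality \cite{OSSS}, and find that clusters have finite mean volume for all $p<p_c$.

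To see why this helps, take $X=\bbH^n$ and let $\tau(s)$ be the probability that two points at distance $s$ are connected. Finite mean volume says that $\int \tau(s)e^{(n-1)s}\rmd s<\infty$. Positive association gives $\tau(ks) \geq \tau(s)^k$, so $\tau(s) \leq e^{-(n-1)s}$. This bound has no constant which could blow up, so it also holds at $p_c$. The argument is that of \cite{growth}, where it controls the smallest connection probability at a given distance. Here the symmetries of the space make it control all of them. Finally, we show that any exponential rate better than $(n-1)/2$, together with the absence of unbounded clusters, implies a finite-size condition. This condition persists slightly above $p_c$ and rules out uniqueness.

\subsection{Definitions}

\begin{definition}[Symmetric spaces]
Let $X=G/K$ be a Riemannian symmetric space of non-compact type, where $G$ is the identity component of the isometry group and $K$ is the stabiliser of an origin $o$. We write $|A|$ for volume, $\#A$ for cardinality, and $B(x,s)$, $\bar B(x,s)$ for open and closed balls.

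Fix a Weyl chamber $\fa^+$, and let $\rho=\frac12\sum_{\alpha>0} m_\alpha\alpha$ be half the sum of the positive roots with their multiplicities. Each $x \in X$ can be written as $k\exp(H)o$ with $k \in K$ and a unique $H \in \overline{\fa^+}$, and $\|H\|=d(o,x)$. Set $\rho(x):=\rho(H)$. Let $\Xi(go,g'o):=\varphi_0(g^{-1}g')$, where $\varphi_0$ is Harish-Chandra's basic spherical function.
\end{definition}

\begin{remark}
In $\bbH^n$, if $d(o,x)=s$ then $\rho(x)=(n-1)s/2$ and $\Xi(o,x)$ is comparable to $(1+s)e^{-\rho(x)}$. In general we use the following standard facts, for which see \cite[Chapters I.5, IV.2 and IV.4]{helgason} and \cite[Section 4.6]{GV}.
\begin{enumerate}
\item[(G1)] We have $\rho(x) \geq c\,d(o,x)$, and for $K$-invariant $f \geq 0$,
\[
\int_X f = c \int_{\fa^+} f(\exp(H)o)\prod_{\alpha>0}(\sinh\alpha(H))^{m_\alpha}\,\rmd H.
\]
\item[(G2)] The function $\Xi$ is symmetric and $G$-invariant, $\Xi \leq 1$, $\log\Xi$ is Lipschitz in each variable, and
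$e^{-\rho(x)} \leq \Xi(o,x) \leq C(1+d(o,x))^C e^{-\rho(x)}$.
\item[(G3)] For all $y,z\in X$, $\int_K \Xi(ky,z)\,\rmd k=\Xi(o,y)\,\Xi(o,z)$.
\end{enumerate}
It follows that $e^{cs} \leq |B(o,s)| \leq e^{Cs}$ for large $s$, and that
\begin{equation}\label{eq:integrable}
\int_X \Xi(o,x)^{5/2}\,\rmd x<\infty.
\end{equation}
\end{remark}

\begin{definition}[The two models]
Let $\eta$ be a Poisson process on $X$ of intensity $\lambda>0$. Give its points independent uniform labels in $[0,1]$, and call a point \emph{black} if its label is at most $p$ and \emph{white} otherwise. The \emph{cell} of $x \in \eta$ is $\{z : d(z,x)=d(z,\eta)\}$ in the Voronoi model, and $\bar B(x,R)$ in the Boolean model. Let $\cB$ be the union of the cells of the black points. A \emph{cluster} is a path component of $\cB$, and $\cC_x$ is the cluster containing $x$, which is empty if $x \notin \cB$.
\end{definition}

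\begin{definition}[Thresholds]
Let $\tau_p(x,y):=\bbP_p[y \in \cC_x]$ and $\theta(p):=\bbP_p[\cC_o \text{ is unbounded}]$. Let $p_c:=\sup\{p \in [0,1]:\theta(p)=0\}$, and let $p_u$ be the infimum of those $p$ for which there is almost surely exactly one unbounded cluster.
\end{definition}

\begin{remark}
In the Boolean model the law of $\cB$ depends only on $p\lambda$ and $R$, so $\lambda$ is just a normalisation. We always take it large enough that
\begin{equation}\label{eq:normalisation}
\tau_1(o,x)>e^{-2\rho(x)} \quad\text{for some } x \in X.
\end{equation}
In the Voronoi model $\tau_1 \equiv 1$, so \eqref{eq:normalisation} holds for every $\lambda$.
\end{remark}

\begin{remark}
In both models $\cB$ grows when black points are added or white points are removed. Events which are increasing in $\cB$ are therefore positively correlated, by the Harris--FKG inequality \cite[Theorem 20.4]{LP}.
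\end{remark}

\subsection{Main results}

Each result holds for the Voronoi model with any $\lambda>0$, and for the Boolean model with any $R>0$.

\begin{theorem}[Non-uniqueness]\label{thm:main}
There exist $p_1 \in (p_c,1)$ and $C<\infty$ such that
\[
\tau_p(x,y) \leq C\,\Xi(x,y) \quad\text{for all } p \leq p_1 \text{ and } x,y \in X.
\]
For every $p \in (p_c,p_1]$ there are almost surely infinitely many unbounded clusters. In particular, $p_c<p_u$.
\end{theorem}

\begin{remark}
We do not treat spaces with a Euclidean factor, such as $\bbH^2\times\mathbb{R}$, or general connection functions.
\end{remark}

We derive Theorem~\ref{thm:main} from a description of the critical model.

\begin{theorem}[The critical model]\label{thm:critical}
We have $\tau_{p_c}(o,x) \leq e^{-2\rho(x)}$ for all $x \in X$. Moreover $p_c<1$ and $\theta(p_c)=0$.
\end{theorem}

This in turn rests on a sharpness result.

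\begin{theorem}[Finite mean volume]\label{thm:sharp}
If $p<p_c$ then $\E_p|\cC_o|<\infty$.
\end{theorem}

\begin{remark}
The statement $\theta(p_c)=0$ is the continuum analogue of \cite{BLPS}, and we prove it because we need it. Exponential decay of the \emph{radius} of subcritical Voronoi clusters is known in $\mathbb{R}^n$ \cite{DRT} and in $\bbH^n$ \cite{LL}. That is not enough here, since balls grow exponentially.
\end{remark}

\section{Proof of main results}

Section~\ref{sec:explore} sets up a way of exploring clusters which handles the dependence caused by large cells. Sections~\ref{sec:critical} and~\ref{sec:criterion} prove Theorems~\ref{thm:critical} and~\ref{thm:main}, assuming Theorem~\ref{thm:sharp}. That theorem is proved in Section~\ref{sec:transitivity} using the high-intensity construction. Constants may depend on $X$, $\lambda$ and $R$.

\subsection{Exploring a cluster}
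\label{sec:explore}

\begin{definition}[Range of dependence]
Let $r(z):=d(z,\eta)$ in the Voronoi model and $r(z):=R$ in the Boolean model. For $A \subseteq X$ and $x \in X$, let
\[
\widehat A:=\bigcup_{w \in A}\bar B(w,r(w)+5),
\qquad
W_x:=\{w : d(x,w) \leq r(w)+5\}.
\]
Thus $x \in \widehat A$ if and only if $W_x$ meets $A$. We say that a function $q$ \emph{decays rapidly} if $e^{as}q(s) \to 0$ as $s \to \infty$ for every $a$.
\end{definition}

The function $r$ is $1$-Lipschitz and does not depend on the colours. Altering the configuration outside $\bar B(z,r(z))$ changes neither $r(z)$ nor whether $z \in \cB$. Since balls grow exponentially, $\bbP[r(z) \geq s]$ decays rapidly.

Fix a maximal set $Y \subset X$ whose points are at mutual distance at least $1$. The balls $B(y,1)$, $y \in Y$, cover $X$, and $\#(Y \cap B(x,s)) \leq e^{Cs}$ for $s \geq 1$.

\begin{lemma}[Cells are small]\label{lem:small}
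The set $W_x$ is closed and contains the geodesic from $x$ to each of its points, and $\bbP[W_x \not\subseteq B(x,s)]$ decays rapidly. Almost surely all cells are bounded, and each bounded set meets finitely many cells.
\end{lemma}

\begin{proof}
The first two claims hold because $r$ is $1$-Lipschitz. If $W_x \not\subseteq B(x,s)$ then $W_x$ has a point at distance exactly $s$ from $x$, so some $y \in Y \cap B(x,s+1)$ has $r(y) \geq s-6$. A union bound gives the rapid decay. The cell of a point of $\eta \cap B(y,1)$ lies in $W_y$, so it is bounded. A cell meeting $B(x,s)$ belongs to a point of $\eta\cap\bar B(x,2s+r(x))$.
\end{proof}

We note three consequences.
\begin{itemize}
\item Let $\Gamma$ be the graph on $\eta$ which joins points whose cells intersect. Cells are closed and star-shaped, so $\cB$ is closed and clusters correspond to black components of $\Gamma$. Bounded clusters correspond to finite components. Every cluster has non-empty interior, so if $\theta(p)=0$ then almost surely all clusters are bounded.
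\item If $\Lambda$ is bounded and $p$ is fixed, then almost surely $\cB \cap \Lambda$ is unchanged by small enough changes of $p$. So probabilities of events determined by $\eta$ and $\cB \cap \Lambda$ are continuous in $p$. As an increasing limit of such probabilities, $\tau_p(x,y)$ is left-continuous in $p$.
\item For $p>0$ and every $s$, we have $\bbP_p[\bar B(o,s) \subseteq \cB]>0$. In the Voronoi model it is enough to have a black point in $B(o,1)$ and no white point in $\bar B(o,2s+1)$. In the Boolean model it is enough to have a black point in each of finitely many small balls.
\end{itemize}

\begin{definition}[Exploration]\label{def:explore}
Let $\Lambda$ be a closed ball, let $S \subset \Lambda$ be a finite set of \emph{seeds}, and let $\cO$ be either $\cB$ or $\cB \cup W_x$ for a given $x$. Let $\cK$ be the union of $S$ and the path components of $\cO \cap \Lambda$ which meet $S$.

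To \emph{inspect} $y \in Y$ is to reveal the coloured points in
\[
D(y):=\bar B(y,\lceil r(y)\rceil+2).
\]
By working outwards from $y$ we can do this without looking outside $D(y)$. It determines $r$ and $\cO$ on $B(y,1)$.

First inspect every $y$ for which $B(y,1)$ contains a seed. Then, in a fixed order and for as long as possible, inspect a new $y$ for which $B(y,1)$ is joined to $S$ by a path in $\cO \cap \Lambda$ covered by the open unit balls around the points already inspected. Let $F$ be the union of the sets $D(y)$ over all inspected $y$.
\end{definition}

\begin{lemma}[The explored region]\label{lem:explore}
The exploration inspects exactly those $y$ for which $B(y,1)$ meets $\cK$. It determines $\cK$, and $\cK \subseteq F \subseteq \widehat\cK$. For deterministic seeds, let $\eta'$ be obtained from the coloured process $\eta$ by resampling it inside $F$. Then $\eta'$ has the same law as $\eta$, and is independent of $(F,\eta \cap F)$.
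\end{lemma}

\begin{proof}
Only finitely many $y$ can be inspected, and each of their unit balls meets $\cK$. Suppose a path in $\cO\cap\Lambda$ starting from a seed leaves the union of these balls. Its first exit point lies in $B(y,1)$ for some uninspected $y$. As this ball is open, it also contains earlier points of the path, so the exploration would not have stopped. This proves the claims about the inspected points, and shows that $\cK$ is determined and $\cK\subseteq F$. If $w \in \cK \cap B(y,1)$ then $D(y) \subseteq \bar B(w,r(w)+5)$, so $F \subseteq \widehat\cK$.

Finally, $F$ takes countably many values, and each event $\{F=F_0\}$ is determined by $\eta \cap F_0$, which is independent of $\eta \setminus F_0$.
\end{proof}

\subsection{The critical model}
\label{sec:critical}

We will not need to exclude the possibility $p_c=0$. In that case $\cB$ is empty at $p_c$ and Theorem~\ref{thm:critical} is trivial, so in this section we assume $p_c>0$.

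\begin{lemma}[Decay of the two-point function]\label{lem:twopoint}
For all $p \leq p_c$ and $x \in X$, $\tau_p(o,x) \leq e^{-2\rho(x)}$. Consequently $p_c<1$.
\end{lemma}

\begin{proof}
Let $0<p<p_c$. By $K$-invariance we may take $x=\exp(H)o$ with $H \in \overline{\fa^+}$. Fix a compact set $U \subset \fa^+$ with non-empty interior. For $H' \in U$ and $j \in \mathbb{N}$, consider the points
\[
o,\ \exp(H)o,\ \exp(2H)o,\ \dots,\ \exp(jH)o,\ \exp(jH+H')o.
\]
Each of the first $j$ consecutive pairs is the image of $(o,x)$ under an isometry, and the last pair is at bounded distance. By Harris--FKG,
\[
\tau_p(o,\exp(jH+H')o) \geq c(p)\,\tau_p(o,x)^j
\]
with $c(p)>0$. We integrate over $jH+U \subset \fa^+$ using (G1) and the inequality $\sinh(a+b) \geq e^a\sinh b$ for $a,b \geq 0$. This gives
\[
\E_p|\cC_o|=\int_X\tau_p(o,z)\,\rmd z \geq c'(p)\big(\tau_p(o,x)e^{2\rho(x)}\big)^j .
\]
The left-hand side is finite by Theorem~\ref{thm:sharp}, and $j$ is arbitrary, so $\tau_p(o,x) \leq e^{-2\rho(x)}$. Left-continuity extends this to $p_c$, and then \eqref{eq:normalisation} shows that $p_c<1$.
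\end{proof}

To show that $\theta(p_c)=0$ we follow the strategy of \cite{locality}, which combines decay of the two-point function with the two-arm estimate of Aizenman, Kesten and Newman \cite{AKN}.

\begin{definition}[Junctions]
Let $h \in (0,1]$, and \emph{mark} each point of $\eta$ independently with probability $1-e^{-h}$. Call a black component marked if it contains a marked point. For $v \in \eta$, let $n_v$ be the number of marked black components of $\Gamma \setminus \{v\}$ adjacent to $v$. Call $v$ a \emph{junction} if it is white and $n_v \geq 2$. Let $\bbP^o_p$ be the law obtained by adding to $\eta$ a point at $o$, with its own independent colour and mark.
\end{definition}

\begin{lemma}[Junctions are rare]\label{lem:junction}
If $0<p<p_c$ then $\bbP^o_p[o \text{ is a junction}] \leq 6\sqrt h/p$.
\end{lemma}

\begin{proof}
By the Mecke equation, all black components are finite $\bbP^o_p$-almost surely. When $o$ is black, let $\cD$ be its component and $\partial\cD$ the set of white neighbours of $\cD$. We have
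\[
\bbP^o_p[o \text{ is a junction}] \leq \E^o_p[n_o;\, o \text{ white}]-\bbP^o_p[n_o \geq 1,\ o \text{ white}].
\]

Any two points of $X$ are exchanged by an isometry, namely the geodesic symmetry about their midpoint. With the Mecke equation, this shows that for any isometry-invariant rule for sending mass between points of the process, the expected masses sent and received by $o$ are equal. Let each marked black component send one unit to each of its white neighbours, with the cost shared equally among its points. Then
\[
\E^o_p[n_o;\, o \text{ white}]=\E^o_p\Big[\frac{\#\partial\cD}{\#\cD};\ o \text{ black},\ \cD \text{ marked}\Big].
\]
Next, $n_o$ is independent of the colour of $o$. If $o$ is black and unmarked and $\cD$ is marked, then $n_o \geq 1$. Hence
\[
\bbP^o_p[n_o \geq 1,\ o \text{ white}] \geq \frac{1-p}{p}\,\bbP^o_p[o \text{ black},\ \cD \text{ marked}]-h.
\]
Averaging over the marks, we obtain
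\begin{equation}\label{eq:AKN}
\bbP^o_p[o \text{ is a junction}] \leq h+\E^o_p\Big[(1-e^{-h\#\cD})\Big(\frac{\#\partial\cD}{\#\cD}-\frac{1-p}{p}\Big);\ o \text{ black}\Big].
\end{equation}

Given $\Gamma$, discover $\cD$ by revealing the colours of its neighbours one at a time, and extend these colours to an infinite iid sequence. Let $T_i$ be the number of whites between the $(i-1)$th and $i$th blacks. If $\#\cD=k$ then $\#\partial\cD \leq T_1+\dots+T_k$. The centred sum $Z_k:=\sum_{i \leq k}(T_i-\frac{1-p}{p})$ has variance at most $k/p^2$. With $m=\lceil 1/h\rceil$, the expectation in \eqref{eq:AKN} is therefore at most
\[
h\,\E\max_{k \leq m}|Z_k|+\E\sup_{k \geq m}\frac{|Z_k|}{k}
\leq \frac{2h\sqrt m}{p}+\frac{2}{p\sqrt m} \leq \frac{5\sqrt h}{p},
\]
by Doob's inequality for the martingale $Z_k$ and the reverse martingale $Z_k/k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
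It remains to show that $\theta:=\theta(p_c)$ is zero. Suppose not. By Lemma~\ref{lem:twopoint} we can choose $x$ with $\tau_{p_c}(o,x) \leq \theta^2/4$. By Harris--FKG, with probability at least $3\theta^2/4$ the clusters $\cC_o$ and $\cC_x$ are unbounded and distinct at $p_c$.

Let $Q$ be the set of points of $\eta$ whose cells meet the geodesic $[o,x]$. Choose $k$ and $b$ so that, with probability at least $1-\theta^2/4$, these cells cover $[o,x]$, $\#Q \leq k$ and $Q \subset B(o,b)$. In the Boolean model we first increase $\lambda$, keeping $p_c\lambda$ fixed, to make the covering likely.

Let $\mathcal{E}$ be the event that these three conditions hold and that $o$ and $x$ lie in distinct marked clusters. Infinite components are almost surely marked, and a finite path which is black at $p_c$ is almost surely black at slightly smaller $p$. So for every $h$,
\[
\liminf_{p \uparrow p_c}\bbP_p[\mathcal{E}] \geq \theta^2/2.
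\]

On $\mathcal{E}$, turn the white points of $Q$ black one at a time. At some step the clusters of $o$ and $x$ merge, and just before that step the point being recoloured is a junction. Given $\eta$, the marks and the colours outside $Q$, each colouring of $Q$ has probability at least $\min(p,1-p)^k$ when $\#Q\leq k$. By the Mecke equation and Lemma~\ref{lem:junction}, for $0<p<p_c$,
\[
\min(p,1-p)^k\,\bbP_p[\mathcal{E}] \leq \bbP_p[B(o,b) \text{ contains a junction}] \leq 6\lambda|B(o,b)|\sqrt h/p.
\]
Letting $p \uparrow p_c$ and then $h \downarrow 0$ gives a contradiction.
\end{proof}

\subsection{A finite-size criterion}
\label{sec:criterion}

Our criterion is in the style of Hammersley \cite{hammersley}, with exits weighted by $\Xi$. Weights of this kind were used for non-uniqueness in \cite{nonunimodular,dickson}. Because of the dependence, we must allow a path to leave the explored region anywhere, and not only at its outer edge.

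\begin{definition}[Weighted exits]
For $L \geq 5$, let $\cK_{x,L}$ be the path component of $x$ in $(\cB \cup W_x) \cap \bar B(x,L)$. Let $E_{x,L}$ be the event that $\cK_{x,L}$ contains a point at distance $L$ from $x$. Define
\[
a(x,v):=\bbP_p\big[E_{x,L},\ v \in \widehat{\cK}_{x,L}\big],
\qquad
A_L(p):=\int_X a(o,v)\,\Xi(o,v)\,\rmd v.
\]
\end{definition}

The kernel $a$ is $G$-invariant, so (G3) gives
\begin{equation}\label{eq:eigen}
\int_X a(x,v)\,\Xi(v,z)\,\rmd v=A_L(p)\,\Xi(x,z) \quad\text{for all } x,z\in X.
\end{equation}
Since $r$ is $1$-Lipschitz, we also have
\begin{equation}\label{eq:contained}
\widehat\cK_{x,L} \subseteq \bar B(x,2L+r(x)+5).
\end{equation}

\begin{lemma}[Finite-size criterion]\label{lem:criterion}
If $A_L(p) \leq \frac12|B(o,1)|$ for some $L \geq 5$, then there is a constant $C$ such that $\tau_p(x,z) \leq C\,\Xi(x,z)$ for all $x,z \in X$.
\end{lemma}

\begin{proof}
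Fix $z$ and a closed ball $\Delta$ centred at $z$. Let $\cC$ be the path component of $z$ in $\cB \cap \Delta$, and set
\[
u(x):=\bbP_p[x \in \widehat\cC\,], \qquad M:=\sup_{x\in X} \frac{u(x)}{\Xi(x,z)}.
\]
Since $u(x) \leq \bbP[W_x \cap \Delta \neq \emptyset]$ decays rapidly in $d(x,z)$, while $\Xi(x,z) \geq e^{-Cd(x,z)}$, we have $M<\infty$. We claim that
\begin{equation}\label{eq:recursion}
u(x) \leq C_L\,\Xi(x,z)+\frac{1}{|B(o,1)|}\int_X a(x,v)u(v)\,\rmd v,
\end{equation}
where $C_L$ does not depend on $x$, $z$ or $\Delta$. Given this, \eqref{eq:eigen} yields $M \leq C_L+M/2$, so $M \leq 2C_L$. As $\cC \subseteq \widehat\cC$, the lemma follows on letting $\Delta \uparrow X$.

If $d(x,z) \leq L$ then \eqref{eq:recursion} is clear, so let $d(x,z)>L$. Explore $\cO=\cB \cup W_x$ in $\bar B(x,L)$ from the seed $x$. Let $F$ and $\eta'$ be as in Lemma~\ref{lem:explore}, and use primes for objects built from $\eta'$.

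Suppose $x \in \widehat\cC$. Then there is a path $\gamma:[0,1] \to \cB \cap \Delta$ from a point of $W_x$ to $z$. Preceding it by the geodesic from $x$ to $\gamma(0)$, which lies in $W_x$, shows that $E_{x,L}$ occurs. Consider the closed set of times $t$ at which
\[
\bar B(\gamma(t),r(\gamma(t))) \cap F \neq \emptyset.
\]
It contains $0$. Indeed, the point of that geodesic at distance $\min(5,d(x,\gamma(0)))$ from $x$ lies in $\cK_{x,L} \subseteq F$, and is within $r(\gamma(0))$ of $\gamma(0)$. Let $t$ be the last such time.

If $t=1$, then \eqref{eq:contained} gives $r(x)+r(z) \geq d(x,z)-2L-5$. The probability of this inequality decays rapidly in $d(x,z)$, so it is at most $C_L\Xi(x,z)$.

Suppose $t<1$. For $s>t$, the configurations $\eta$ and $\eta'$ agree on $\bar B(\gamma(s),r(\gamma(s)))$, so $\gamma(s) \in \cB'$ and $r'(\gamma(s))=r(\gamma(s))$. Both statements extend to $s=t$, because $\cB'$ is closed and $r,r'$ are continuous. Thus $w:=\gamma(t)$ lies in $\cC'$, and some $v \in F$ has $d(v,w) \leq r'(w)$. In particular $B(v,2) \subseteq \widehat{\cC'}$, where the hat is taken with respect to $\eta'$. Since $F$ is a union of balls of radius at least $2$, the set $F \cap B(v,2)$ contains a ball of radius $1$. Hence
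\[
\one_{E_{x,L}}\,\big|F \cap \widehat{\cC'}\big| \geq |B(o,1)|.
\]
By Lemma~\ref{lem:explore}, $\eta'$ is independent of $F$ and $E_{x,L}$. So the left-hand side has expectation
\[
\int_X \bbP_p[E_{x,L},\ v \in F]\,u(v)\,\rmd v \leq \int_X a(x,v)u(v)\,\rmd v,
\]
and Markov's inequality completes the proof of \eqref{eq:recursion}.
\end{proof}

\begin{lemma}[The criterion holds at $p_c$]\label{lem:holds}
As $L \to \infty$, $A_L(p_c) \to 0$.
\end{lemma}

\begin{proof}
We work at $p_c$. Let $\cK$ be the union of $W_o$ and the clusters which meet it. Then $\cK_{o,L} \subseteq \cK$, so
\[
A_L(p_c) \leq \E_{p_c}\Big[\one_{E_{o,L}}\int_{\widehat\cK}\Xi(o,v)\,\rmd v\Big].
\]
By Lemma~\ref{lem:small} and Theorem~\ref{thm:critical}, $\cK$ is almost surely bounded, so $\one_{E_{o,L}} \to 0$ almost surely. By dominated convergence and \eqref{eq:integrable}, it suffices to show that
\begin{equation}\label{eq:threehalves}
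\bbP_{p_c}[v \in \widehat\cK] \leq C\,\Xi(o,v)^{3/2}.
\end{equation}

For $s \geq 1$, let $J_s$ be the event that $B(o,s)$ and $B(v,s)$ intersect or are met by a common cluster. By Harris--FKG, Theorem~\ref{thm:critical} and (G2), the probability that a cluster meets both $B(y,1)$ and $B(y',1)$ is at most $C\,\Xi(y,y')^2$. (If $p_c=0$ it is zero.) Sum this over $y \in Y \cap B(o,s+1)$ and $y' \in Y \cap B(v,s+1)$. As $\log\Xi$ is Lipschitz, we get
\[
\bbP_{p_c}[J_s] \leq e^{Cs}\,\Xi(o,v)^2.
\]
This bound also covers the case where the two balls intersect, since its right-hand side is then at least $1$ for a suitable $C$.

Let $\Sigma$ be the least integer $s\geq1$ with $W_o \subseteq B(o,s)$ and $W_v \subseteq B(v,s)$. If $v \in \widehat\cK$ then $W_v$ meets $\cK$, so $J_\Sigma$ occurs. By H\"older's inequality,
\[
\bbP_{p_c}[v \in \widehat\cK] \leq \sum_{s \geq 1}\bbP[\Sigma=s]^{1/4}\,\bbP_{p_c}[J_s]^{3/4}.
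\]
By Lemma~\ref{lem:small}, $\bbP[\Sigma=s]$ decays rapidly, uniformly in $v$. This gives \eqref{eq:threehalves}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $L$ with $A_L(p_c) \leq \frac14|B(o,1)|$. The random variable
\[
\one_{E_{o,L}}\int_{\widehat\cK_{o,L}}\Xi(o,v)\,\rmd v
\]
has mean $A_L(p)$ and depends only on $\eta$ and $\cB \cap \bar B(o,L)$. By \eqref{eq:contained} it is at most $|B(o,2L+r(o)+5)|$, which is integrable. So $A_L$ is continuous in $p$, and Lemma~\ref{lem:criterion} applies at some $p_1 \in (p_c,1)$. The bound on $\tau_p$ for $p\leq p_1$ follows by monotonicity.

Let $p \in (p_c,p_1]$. By ergodicity the number of unbounded clusters is almost surely a constant $k \geq 1$. Suppose $k$ is finite, and take $k+1$ points of $X$. By Harris--FKG they all lie in unbounded clusters with probability at least $\theta(p)^{k+1}>0$, and on that event two of them are connected. But $\tau_p \leq C\Xi$, so the probability that two of them are connected tends to zero as their mutual distances grow. Hence $k=\infty$. For $p \leq p_c$ there is no unbounded cluster, so $p_u \geq p_1$.
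\end{proof}

\subsection{Asymptotic vertex-transitivity}
\label{sec:transitivity}

It remains to prove Theorem~\ref{thm:sharp}. On a transitive graph, one explores the clusters of a sparse ghost field and uses the fact that \emph{every} vertex is unlikely to be examined \cite{exponents}. Given $\eta$, there is no such uniform bound, because some cells are very large. The construction of \cite{higgs} restores it, since the geometry of the cells becomes part of the percolation configuration. (For a version of the OSSS inequality stated directly for Poisson processes, see \cite{LPY}.)

\begin{definition}[Ghost field]
Let $\cG$ be a Poisson process on $X$ of intensity $h>0$, independent of everything else, and let
\[
m_h(p):=\bbP_p[\cC_o \cap \cG \neq \emptyset]=\E_p\big[1-e^{-h|\cC_o|}\big].
\]
\end{definition}

\begin{definition}[High-intensity construction]
Let $\Lambda \subset \Lambda'$ be closed balls centred at $o$. Let $\bbP'_s$ be the law of the model with parameter $s$ built only from the points in $\Lambda'$. If there are none, we set $\cB=\emptyset$, and $r=\infty$ in the Voronoi model.

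Let $\eta_N$ be a Poisson process in $\Lambda'$ of intensity $N\lambda$, whose points we call \emph{sites}. Independently declare each site to be black, white or absent, with probabilities $s/N$, $(1-s)/N$ and $1-1/N$. The sites which are not absent have law $\bbP'_s$. Write $P_N$ and $E_N$ for probability and expectation given $\eta_N$. Let $F$ be the region revealed by exploring $\cB$ in $\Lambda$ from the seeds $\cG \cap \Lambda$.
\end{definition}

If $\Phi$ is a $[0,1]$-valued function of the black points, the white points and $\cG$, then adding a site changes $E_N\Phi$ by at most $1/N$. The Poincar\'e inequality for Poisson processes \cite[Theorem 18.7]{LP} therefore gives
\begin{equation}\label{eq:poincare}
\Var(E_N\Phi) \leq \lambda|\Lambda'|/N.
\end{equation}

\begin{proposition}[No atypical sites]\label{prop:transitivity}
Let $p_*>0$. There is a constant $C=C(p_*)$, and there are numbers $\eps(\Lambda,\Lambda')$ tending to zero as $\Lambda' \uparrow X$ with $\Lambda$ fixed, such that the following holds. For all $h>0$, $p \geq p_*$ and $s \leq p$, with probability tending to one as $N \to \infty$,
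\[
\max_{x \in \eta_N}P_N[x \in F] \leq \delta:=C\sqrt{m_h(p)}+\eps(\Lambda,\Lambda').
\]
\end{proposition}

\begin{proof}
We first consider the same exploration in the model on the whole of $X$. If $y \in Y$ is inspected, then the event $I_y$ occurs that $B(y,1)$ contains a point of $\cG$ or meets a cluster containing one. On $I_y \cap \{B(y,1) \subseteq \cB\}$ the cluster $\cC_y$ meets $\cG$. So by Harris--FKG,
\[
\bbP_s[I_y] \leq \bbP_p[I_y] \leq C(p_*)\,m_h(p).
\]
If $D(y)$ meets $B(w,1)$ then $r(y) \geq d(w,y)-4$. By Cauchy--Schwarz and the rapid decay of the tail of $r(y)$, for every $w \in Y$,
\[
\bbP_s[F \cap B(w,1) \neq \emptyset]
\leq \sum_{y \in Y}\sqrt{\bbP_s[I_y]\,\bbP[r(y) \geq d(w,y)-4]}
\leq C_0\sqrt{m_h(p)}.
\]

Let $\eps(\Lambda,\Lambda')$ be the probability that $D(y) \not\subseteq \Lambda'$ for some $y \in Y$ whose unit ball meets $\Lambda$. It does not depend on $s$ or $h$, and tends to zero as $\Lambda'\uparrow X$. Outside this event, discarding the points not in $\Lambda'$ changes neither $\cB \cap \Lambda$ nor the exploration. Thus
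\[
\bbP'_s[F \cap B(w,1) \neq \emptyset] \leq C_0\sqrt{m_h(p)}+\eps(\Lambda,\Lambda').
\]
Finitely many of the balls $B(w,1)$ cover $\Lambda'$. Apply \eqref{eq:poincare} and Chebyshev's inequality to each of the corresponding events. As $m_h(p)>0$, the proposition follows with $C=2C_0$.
\end{proof}

We use the two-function OSSS inequality \cite{OSSS} in the following form. Let $\omega$ have finitely many independent coordinates, each taking finitely many values. Suppose that a decision tree determines $g(\omega) \in \{0,1\}$, and queries coordinate $i$ with probability $\delta_i$. Then for any $[0,1]$-valued function $f$,
\begin{equation}\label{eq:OSSS}
\Cov(f,g) \leq \sum_i\delta_i\,\E|f(\omega)-f(\omega^{i})|,
\end{equation}
where $\omega^i$ is $\omega$ with coordinate $i$ resampled.

\begin{lemma}[Reducing $p$ slightly]\label{lem:reduce}
Let $p_*>0$. There is a constant $C=C(p_*)$ such that if $p_* \leq q<p$ and $m_h(p) \leq u<1$, then
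\[
(1-u)\,m_{h/4}(q) \leq \frac u4+\frac{Cu^{3/2}}{p-q}.
\]
\end{lemma}

\begin{proof}
Let $\cC^\Lambda$ be the path component of $o$ in $\cB \cap \Lambda$, and set
\[
f:=1-e^{-h|\cC^\Lambda|/4}, \qquad g:=1-e^{-h|\cC^\Lambda|}.
\]
Let $s \in [q,p]$ and use the high-intensity construction. Given $\eta_N$ and $\cG$, the exploration is a decision tree on the states of the sites. It queries only sites in $F$, and it determines the indicator of $\{\cC^\Lambda \cap \cG \neq \emptyset\}$. The average of this indicator over $\cG$ is $g$, while $f$ does not depend on $\cG$. So applying \eqref{eq:OSSS} and averaging over $\cG$ gives
\[
\Cov_N(f,g) \leq \sum_{x \in \eta_N}P_N[x \in F]\,E_N|f(\omega)-f(\omega^x)|.
\]

The function $f$ is increasing in the state of each site, for the order white $<$ absent $<$ black. Let $\nabla_xf \in [0,1]$ be the difference between its values when $x$ is black and when $x$ is white. Resampling $x$ has no effect if $x$ is absent both before and after, so
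\[
E_N|f(\omega)-f(\omega^x)| \leq \frac2N E_N\nabla_xf.
\]
On the other hand, $\frac{\rmd}{\rmd s}E_Nf=\frac1N\sum_xE_N\nabla_xf$. Therefore
\[
\Cov_N(f,g) \leq 2\max_{x \in \eta_N}P_N[x \in F]\cdot\frac{\rmd}{\rmd s}E_Nf.
\]

Now take expectations and let $N \to \infty$. By \eqref{eq:poincare}, the mean of the left-hand side converges to $\Cov'_s(f,g)$. On the right, the derivative lies between $0$ and $\#\eta_N/N$, which is bounded in $L^2$. So the exceptional event in Proposition~\ref{prop:transitivity} contributes nothing in the limit, and
\[
\Cov'_s(f,g) \leq 2\delta\,\frac{\rmd}{\rmd s}\E'_sf.
\]
Integrate over $s \in [q,p]$, then let $\Lambda' \uparrow X$, and then let $\Lambda \uparrow X$. Writing $f$ and $g$ now for the same functions of $|\cC_o|$, bounded convergence gives
\begin{equation}\label{eq:integrated}
\int_q^p\Cov_s(f,g)\,\rmd s \leq C\sqrt{m_h(p)}\;m_{h/4}(p) \leq Cu^{3/2}.
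\end{equation}

Finally, $(1-e^{-t/4})e^{-t} \leq te^{-t}/4 \leq (1-e^{-t})/4$ for $t\geq0$, so $f(1-g) \leq g/4$. For $s \in [q,p]$ it follows that
\[
\Cov_s(f,g)=(1-\E_sg)\,\E_sf-\E_s[f(1-g)] \geq (1-u)\,m_{h/4}(q)-\frac u4.
\]
Substituting this into \eqref{eq:integrated} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $0<p_*<p_0<p_c$. Taking $p-q=u^{1/4}$ in Lemma~\ref{lem:reduce}, we find a constant $C_1$ such that for all $u \leq 1/2$ and $p \geq p_*+u^{1/4}$,
\[
m_h(p) \leq u \quad\Longrightarrow\quad m_{h/4}(p-u^{1/4}) \leq \frac u4\big(1+C_1u^{1/4}\big).
\]
Given $u_0>0$, define $u_{j+1}:=\frac{u_j}{4}(1+C_1u_j^{1/4})$. If $u_0$ is small enough then $u_j \leq 2^{-j}u_0$ for all $j$, and $\sum_ju_j^{1/4} \leq p_0-p_*$. In particular the product $\prod_j(1+C_1u_j^{1/4})$ converges, so $4^ju_j$ is bounded.

Since $p_0<p_c$, the cluster $\cC_o$ has finite volume almost surely at $p_0$, and we can choose $h$ with $m_h(p_0) \leq u_0$. By induction, $m_{4^{-j}h}(p_0-\sum_{i<j}u_i^{1/4}) \leq u_j$, and hence $m_{4^{-j}h}(p_*) \leq u_j$, for every $j$. By monotone convergence,
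\[
\E_{p_*}|\cC_o|=\lim_{j \to \infty}\frac{m_{4^{-j}h}(p_*)}{4^{-j}h} \leq \frac1h\sup_j4^ju_j<\infty.\qedhere
\]
\end{proof}

\end{document}
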